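\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Interior regularity criteria and the number of singular points for the Navier--Stokes equations with no condition on the vertical velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove interior regularity criteria for suitable weak solutions of the 3-D Navier--Stokes equations in which only the horizontal velocity $u_h=(u_1,u_2)$ appears. The Caffarelli--Kohn--Nirenberg criterion holds with $\na u_h$ in place of $\na u$. A bound of any size on suitable scaling invariant norms of $u_h$ implies a bound on the scaled energy of the whole velocity. From this we obtain the Escauriaza--Seregin--\v Sver\'ak theorem for two components: if $u_h\in L^\infty_tL^3_x$ locally, then $u$ is regular. We also bound the number of singular points at each time when $u_h\in L^{q,\infty}_tL^{p,\infty}_x$ with $\frac3p+\frac2q=1$, $3\le p<\infty$.
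\end{abstract}

\section{Introduction}

This paper concerns the incompressible Navier--Stokes equations in three space dimensions,
\begin{equation}\label{NS}
\p_tu-\Delta u+u\cdot\na u+\na\pi=0,\qquad \dv u=0,
\end{equation}
for a velocity $u=(u_h,u_3)$, $u_h=(u_1,u_2)$, and a pressure $\pi$.

Global weak solutions of finite energy go back to Leray \cite{Le}. Caffarelli, Kohn and Nirenberg \cite{CKN} showed that the singular set of a suitable weak solution is null for the one-dimensional Hausdorff measure (see also \cite{Lin,LS}). Their argument rests on the fact that the origin is a regular point as soon as
\begin{equation}\label{CKN}
\limsup_{r\to0}\ r^{-1}\int_{Q_r}|\na u|^2\,dxdt\le\ep .
\end{equation}
Gustafson, Kang and Tsai \cite{GKT} proved similar criteria for other scaled norms, among them
\[
G(u,p,q;r)=r^{1-\frac3p-\frac2q}\|u\|_{L^q_tL^p_x(Q_r)},\qquad 1\le\tfrac3p+\tfrac2q\le2 .
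\]
Wang and Zhang \cite{WZ} found that, in \eqref{CKN} and for $\frac3p+\frac2q<2$, smallness is needed only for $u_h$, provided that the same quantity stays bounded for the whole velocity.

Later work went in two directions. In \cite{WW,KRZ,KN} the bound on the whole velocity is kept, and smallness is required of a single component. Wang, Zhang and Zhang \cite{WZZ} instead dropped the hypothesis on $u_3$, at the price of a stronger one on $u_h$. They need either exponents on the Serrin line ($\frac3p+\frac2q=1$, $2<q<\infty$ for $u_h$, and $\frac3p+\frac2q=2$ for $\na u_h$), or scaled norms over the infinite cylinders $\{|x_h|<r\}$. In both cases the scaled norm of $u_h$ has to tend to zero. We also mention that Wang and Wu \cite{WW} obtained \eqref{CKN} with the horizontal derivatives of all three components.

In the first part of this paper we prove the following statements, in which nothing is assumed about $u_3$.
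\begin{itemize}
\item The criterion \eqref{CKN} holds with $\na u_h$ in place of $\na u$ (Theorem \ref{thm:grad}).
\item If $\frac1p+\frac1q\le\frac12$ and $G(u_h,p,q;r)$ is small as $r\to0$, then the origin is regular. If $\frac1p+\frac1q<\frac12$ and $G(u_h,p,q;r)$ is merely bounded, then the scaled energy of the whole velocity is bounded (Theorem \ref{thm:vel}).
\end{itemize}
Thus, for $\frac1p+\frac1q<\frac12$, the control of $u_3$ assumed in \cite{WZ,WW,KRZ,KN} can be derived from the control of $u_h$.

For the second statement we work in cylinders of radius $r$ and height $2ar$. The aspect ratio $a$ is at first so large, depending on the solution, that vertical transport is a small perturbation. We prove a decay estimate which is uniform in $a$, and then halve $a$ repeatedly until it no longer depends on the solution. Our test function is the two-dimensional backward heat kernel, which was used in infinite cylinders in \cite{WZZ}. For the first statement there is a further difficulty: $\na u_h$ does not control the mean of $u_h$, which may be as large as the logarithm of the scaled energy. We beat this logarithm by a power, gained at a well chosen height and carried to the origin by the identity $\p_3u_3=-\dv_hu_h$. At that height we use cylinders which follow the averaged flow, a device taken from \cite{CV,Va}.

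The second part deals with the Ladyzhenskaya--Prodi--Serrin classes $L^q_tL^p_x$, $\frac3p+\frac2q=1$. For $3<p<\infty$ it suffices that $u_h$ belongs to such a class \cite{WZZ,BW}. For one component, Chae and Wolf \cite{CW} treated $\frac3p+\frac2q<1$, and Wang, Wu and Zhang \cite{WWZ} treated $L^{q,1}_tL^p_x$ with $3<p<\infty$. All these norms become small on short time intervals, which fails in $L^\infty_tL^3_x$. That case was settled for the whole velocity by Escauriaza, Seregin and \v Sver\'ak \cite{ESS}; see \cite{Ph} for Lorentz spaces. In \cite{WZ} it was extended to $u_h\in L^\infty_tL^{3,\ell}_x$, $\ell<\infty$, under the additional hypotheses $u_3\in L^\infty_tBMO^{-1}$ and $u_3(t)\in VMO^{-1}$. We remove both of them and make the result local (Theorem \ref{thm:ESS}). In particular,
\[
u_h\in L^\infty(-1,0;L^3(B_1))\quad\Longrightarrow\quad u\ \text{is regular in}\ B_1\times(-1,0].
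\]

Finally, the number of singular points at a given time is known to be finite if $u\in L^{q,\infty}_tL^p_x$ with $3<p<\infty$ \cite{WZ}, or if $u\in L^\infty_tL^{3,\infty}_x$ \cite{CWY,Se2}; see also \cite{WWY,Ba}. We show that $u_h\in L^{q,\infty}_tL^{p,\infty}_x$, $3\le p<\infty$, is enough (Theorem \ref{thm:number}).

Section 2 fixes the notation and lists the results we quote. The interior criteria are proved in Section 3, where we also say which exponents remain open. They are applied to the two classical criteria in Section 4 and to the singular set in Section 5. The appendix contains the estimates for the velocity and the pressure in long cylinders.

\section{Definitions and notations}

For $z_0=(x_0,t_0)$ let $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0)$. We write $x=(x_h,x_3)$, $B'_r=\{x_h\in\R^2:|x_h|<r\}$ and $Z_r=B_r'\times(-r,r)$. The mean of $f$ over a set $S$ is $(f)_S$. The letter $c$ denotes a constant which may change from line to line; in Sections 3 and 6 it is absolute unless a dependence is indicated.

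\begin{Definition}
A pair $(u,\pi)$ is a suitable weak solution in $Q_R$ if $u\in L^\infty_tL^2_x\cap L^2_tH^1_x(Q_R)$, $\pi\in L^{3/2}(Q_R)$, the equations \eqref{NS} hold in distributions, and
\[
\int|u|^2\phi\,dx\Big|_{t}+2\int_{-R^2}^t\!\int|\na u|^2\phi\le\int_{-R^2}^t\!\int|u|^2(\p_t\phi+\Delta\phi)+(|u|^2+2\pi)u\cdot\na\phi
\]
for a.e.\ $t$ and every smooth $\phi\ge0$ vanishing near the parabolic boundary. We call $z_0$ regular if $u$ is bounded in some $Q_r(z_0)$, and singular otherwise.
\end{Definition}

We always take the representative of $u$ which is weakly continuous in $L^2(B_R)$ on $[-R^2,0]$. The following quantities are invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$, $\pi\mapsto\lambda^2\pi(\lambda x,\lambda^2t)$:
\begin{gather*}
A(u,r,z_0)=\sup_{t_0-r^2<t<t_0}r^{-1}\int_{B_r(x_0)}|u|^2,\qquad E(u,r,z_0)=r^{-1}\int_{Q_r(z_0)}|\na u|^2,\\
C(u,r,z_0)=r^{-2}\int_{Q_r(z_0)}|u|^3,\qquad D(\pi,r,z_0)=r^{-2}\int_{Q_r(z_0)}|\pi|^{3/2},\\
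G(u,p,q;r,z_0)=r^{1-\frac3p-\frac2q}\|u\|_{L^q_tL^p_x(Q_r(z_0))}.
\end{gather*}
We omit $z_0$ when it is the origin, and $u,\pi$ when no confusion can arise. We recall the standard inequalities (see \cite{LS,Se1})
\begin{gather}
C(r)^{2/3}+r^{-1}\|u\|_{L^{10/3}(Q_r)}^2\le c\,(A+E)(r),\label{interp}\\
D(\theta r)\le c\,\theta D(r)+c\,\theta^{-2}C(r),\qquad 0<\theta<1.\label{press}
\end{gather}
By iteration, bounds on $\sup_{r\le r_0}(A+E)(r)$ and on $D(r_0)$ give a bound on $\sup_{r\le r_0}(C+D)(r)$, and
\begin{equation}\label{CD}
\limsup_{r\to0}(C+D)(r)\le c\limsup_{r\to0}(A+E)(r)^{3/2}.
\end{equation}

We close the section with the results that we quote. Part (a) below is the usual criterion for $C+D$, combined with \eqref{press}.

\begin{Proposition}[\cite{CKN,Lin,LS,ESS}]\label{prop:CKN}
Let $(u,\pi)$ be a suitable weak solution in $Q_r(z_0)$.
\begin{enumerate}
\item[(a)] For each $K$ there are $\ep_K,\theta_K>0$ such that $D(r,z_0)\le K$ and $C(r,z_0)\le\ep_K$ imply $|\na^ku|\le c(k,K)r^{-1-k}$ in $Q_{\theta_Kr}(z_0)$ for all $k\ge0$.
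\item[(b)] There is an absolute $\ep_0>0$ such that $z_0$ is regular if $\limsup_{\rho\to0}E(\rho,z_0)\le\ep_0$.
\item[(c)] Outside a relatively closed set of zero one-dimensional Hausdorff measure, $u$ and all its spatial derivatives are locally bounded.
\end{enumerate}
\end{Proposition}

\begin{Proposition}[\cite{KRZ}, see also \cite{KN}]\label{prop:KRZ}
For each $K$ there is $\ep'_K>0$ with the following property. If a suitable weak solution in $Q_r(z_0)$ satisfies $(C+D)(r,z_0)\le K$, and $C(u\cdot e,r,z_0)\le\ep_K'$ for some unit vector $e$, then $z_0$ is regular.
\end{Proposition}

\begin{Proposition}[{\cite[Theorems 4.1 and 5.1]{ESS}}]\label{prop:ESS}
Suppose that $\omega,\na\omega,\na^2\omega,\p_t\omega$ are bounded and $|\p_t\omega-\Delta\omega|\le K(|\omega|+|\na\omega|)$ in $O\times(t_1,t_2)$. Then $\omega\equiv0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $O$ is a half space and $\omega(\cdot,t_2)=0$;
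\item[(b)] $O$ is a ball and $\omega=0$ in $O'\times(t_1,t_2)$ for some nonempty open $O'\subset O$.
\end{enumerate}
\end{Proposition}

\section{Interior regularity criteria of suitable weak solutions}

Our main results are the following.

\begin{Theorem}\label{thm:vel}
There is an absolute constant $\ep_1>0$ with the following property. Let $(u,\pi)$ be a suitable weak solution of \eqref{NS} in $Q_1$, let $2\le p,q\le\infty$, and put
\[
\kappa=1-\frac2p-\frac2q,\qquad M=\limsup_{r\to0}G(u_h,p,q;r).
\]
\begin{enumerate}
\item[(i)] If $\kappa>0$ and $M<\infty$, then $\displaystyle\limsup_{r\to0}\big(A(u,r)+E(u,r)\big)\le c(\kappa)(1+M)^{3/\kappa}$.
\item[(ii)] If $\kappa\ge0$ and $M\le\ep_1$, then $(0,0)$ is regular.
\item[(iii)] If for some $r_0\in(0,\frac12)$ one has $G(u_h,3,3;r,(x_3e_3,0))\le\ep_1$ whenever $r\le r_0$ and $|x_3|\le r_0$, then $(0,0)$ is regular.
\end{enumerate}
\end{Theorem}

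\begin{Theorem}\label{thm:grad}
There is an absolute constant $\ep_2>0$ such that a suitable weak solution of \eqref{NS} in $Q_1$ is regular at $(0,0)$ if
\[
\limsup_{r\to0}\ r^{-1}\int_{Q_r}|\na u_h|^2\,dxdt\le\ep_2 .
\]
\end{Theorem}

Theorem \ref{thm:vel}(i), \eqref{CD} and Proposition \ref{prop:KRZ} immediately give a criterion in which one component is small, a second is bounded and the third is free.

\begin{Corollary}
Under the hypotheses of Theorem \ref{thm:vel}(i) there is $\ep_3=\ep_3(M,\kappa)>0$ such that $(0,0)$ is regular if $\liminf_{r\to0}C(u\cdot e,r)\le\ep_3$ for some unit vector $e$.
\end{Corollary}

\begin{Remark}
Theorem \ref{thm:vel}(ii) includes the conditions that $A(u_h,r)$ or $r^{-1}\int_{Q_r}|u_h|^4$ be small. By H\"older's inequality, Theorem \ref{thm:grad} covers all scaled $L^q_tL^p_x$ norms of $\na u_h$ with $p,q\ge2$. Theorem \ref{thm:vel}(iii) asks for smallness on each ball along a vertical segment, whereas the case $p=q=3$ of \cite[Theorem 1.2]{WZZ} asks for smallness of the sum over these balls.
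\end{Remark}

\begin{Remark}
We do not reach all the exponents that \cite{WZ} allows when $u_3$ is controlled. In particular, we do not know whether smallness of $C(u_h,r)$ at the single point $(0,0)$ implies regularity, or whether the scaled energy is bounded when $\kappa=0$ and $M$ is large. Our method also leaves open the corresponding questions for one component.
\end{Remark}

The proof of Theorem \ref{thm:vel} uses long cylinders. Until the end of that proof, $a\ge1$, $\theta$ and the radii of long cylinders are powers of two. For $r\le r_a:=1/(2a)$ set
\[
\Omega_r=B_r'\times(-ar,ar),\qquad P_r=\Omega_r\times(-r^2,0),
\]
so that $Q_r\subset P_r\subset Q_{2ar}\subset Q_1$. Define
\[
F_a(r)=\frac1{a^3r}\Big(\sup_{-r^2<t<0}\int_{\Omega_r}|u|^2+\int_{P_r}|\na u|^2\Big),\qquad
g_a(r)=a^{-\frac1p}r^{1-\frac3p-\frac2q}\|u_h\|_{L^q_tL^p_x(P_r)},
\]
and put $N_a=F_a+g_a^2$ and $K_0=A(u,1)+E(u,1)+\|\pi\|_{L^{3/2}(Q_1)}$. We assume that
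\begin{equation}\label{adm}
2\le p,q\le\infty,\qquad \frac3{2p}+\frac1{pq}+\frac1q\le1 .
\end{equation}
This holds if $\kappa\ge0$, and also if $p=q=3$.

For given $a$ and $r$ we use the variables
\begin{equation}\label{var}
y=\Big(\frac{x_h}r,\frac{x_3}{ar}\Big),\quad s=\frac t{r^2},\quad U=\frac ra\,u,\quad V=ru_h=aU_h,\quad \Pi=\frac{r^2}{a^2}\,\pi ,
\end{equation}
and write $\na^a=(\na_h,a^{-1}\p_3)$ and $W=(V,U_3)$. Then $P_r$ becomes $Z_1\times(-1,0)$, we have $\dv_yW=0$, and on this cylinder
\[
F_a(r)=\|U\|_{L^\infty_sL^2_y}^2+\|\na^aU\|^2_{L^2_sL^2_y},\qquad g_a(r)=\|V\|_{L^q_sL^p_y}.
\]

\begin{Lemma}\label{lem:step}
Assume \eqref{adm}. For $r\le r_a$ and $\theta\le\frac18$,
\[
F_a(\theta r)\le c\,\theta\log\frac1\theta\,F_a(r)+c_\theta N_a(r)^{1/2}\Big(\sum_{r\le\rho\le r_a}\Big(\frac r\rho\Big)^{1/2}N_a(\rho)+K_0r^{1/3}\Big),
\]
where $c_\theta$ depends only on $\theta$.
\end{Lemma}

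\begin{proof}
The pair $(4,q)$ satisfies \eqref{adm} for every $q\ge2$, so by H\"older's inequality in $Z_1$ we may assume $p\le4$. Write $N=N_a(r)$. In the variables \eqref{var} the local energy inequality reads
\[
\int|U|^2\phi\,dy\Big|_s+2\iint|\na^aU|^2\phi\le\iint|U|^2(\p_s+\Delta_h+a^{-2}\p_3^2)\phi+\iint(|U|^2+2\Pi)\,W\cdot\na\phi .
\]
We take
\[
\phi=\frac1{\theta^2-s}\exp\Big(-\frac{|y_h|^2}{4(\theta^2-s)}\Big)\zeta_1(y_h,s)\zeta_2(y_3),
\]
where the cutoff $\zeta_1\zeta_2$ equals $1$ on $Z_{1/8}\times(-\frac1{64},0]$ and is supported in $Z_{1/4}\times(-\frac1{16},0]$. Then $\phi\ge c^{-1}\theta^{-2}$ on $Z_\theta\times(-\theta^2,0)$, $|\na\phi|\le c_\theta$, and
\[
|(\p_s+\Delta_h+a^{-2}\p_3^2)\phi|\le c\,(\theta^2-s)^{-1}.
\]
Hence
\[
\theta^{-1}F_a(\theta r)\le c\log\frac1\theta\,F_a(r)+c_\theta\int_{-1}^0\!\int_{Z_{1/4}}(|U|^2+|\Pi|)\,|W| .
\]
Split $\Pi=\Pi_0+\Pi_1+\Pi_2$ as in Lemma \ref{lem:press}. By Lemmas \ref{lem:aniso} and \ref{lem:press}, the function $|U|^2+|\Pi_0|$ has norm at most $cN$ in $L^{q'}_sL^{p'}_y$ and in $L^1_sL^2_y$. We pair the first norm with $V\in L^q_sL^p_y$ and the second with $U_3\in L^\infty_sL^2_y$, and obtain a contribution $cN^{3/2}$.

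The term with $\Pi_1$ gives the sum in the statement, because $\|W\|_{L^2_sL^2_y}\le cN^{1/2}$. Since also $\|W\|_{L^\infty_sL^2_y}\le aN^{1/2}$, we have $\|W\|_{L^3_sL^2_y}\le ca^{1/3}N^{1/2}$. So $\Pi_2$ contributes at most $cK_0r^{2/3}a^{1/3}N^{1/2}\le cK_0r^{1/3}N^{1/2}$.
\end{proof}

\begin{Proposition}\label{prop:long}
There is an absolute $\eta\in(0,\ep_0]$ with the following property. Assume \eqref{adm}, and let $a_*\ge1$ be a power of two such that $g_a(r)^2\le\eta$ for all $a\ge a_*$ and $r\le r_a$. Then
\[
\sup_{0<r\le1}(A+E)(r)\le c(a_*,K_0),\qquad\limsup_{r\to0}(A+E)(r)\le\eta a_*^3 .
\]
\end{Proposition}

\begin{proof}
Fix $\theta$ so that the first coefficient in Lemma \ref{lem:step} is at most $\frac1{16}$. If $a\ge a_*$ and $F_a(\rho)\le\eta$ for $r\le\rho\le r_a$, the lemma gives
\begin{equation}\label{iter}
F_a(\theta r)\le\frac\eta{16}+c_1\eta^{3/2}+c_1\eta^{1/2}K_0r^{1/3}
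\end{equation}
with an absolute $c_1$. We fix $\eta\le\ep_0$ such that $c_1\eta^{1/2}\le\frac1{16}$.

For $\theta r_a\le r\le r_a$ we have $F_a(r)\le2K_0\theta^{-1}a^{-2}$. Choose $a\ge a_*$, depending only on $a_*$ and $K_0$, so large that this is at most $\eta$ and that $c_1K_0r_a^{1/3}\le\frac12\eta^{1/2}$. By \eqref{iter} and induction, $F_a(r)\le\eta$ for all $r\le r_a$. Since $(A+E)(r)\le a^3F_a(r)$, the first assertion follows.

Now suppose that $\limsup_{r\to0}F_a(r)\le\eta$ for some $a\ge a_*$. Then $N_a$ is bounded, and we may pass to the upper limit in the sum of Lemma \ref{lem:step}. As in \eqref{iter}, we get $\limsup_{r\to0}F_a(r)\le\eta/8$. If $a>a_*$, the inequality $F_{a/2}\le8F_a$ shows that our supposition holds for $a/2$ as well. After finitely many steps we arrive at $\limsup_{r\to0}F_{a_*}(r)\le\eta/8$. Passing from dyadic to arbitrary radii costs a factor $2$, and the second assertion follows.
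\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vel}]
Let $\ep_1=\eta^{1/2}/4$. In (i) and (ii) we may rescale so that $G(u_h,p,q;r)\le M+\ep_1$ for all $r\le1$. As $P_r\subset Q_{2ar}$,
\begin{equation}\label{ga}
g_a(r)\le2a^{-\kappa}G(u_h,p,q;2ar)\le2a^{-\kappa}(M+\ep_1).
\end{equation}
In case (i), Proposition \ref{prop:long} applies with $a_*\le c(\kappa)(1+M)^{1/\kappa}$. In case (ii) it applies with $a_*=1$, and Proposition \ref{prop:CKN}(b) gives regularity.

In case (iii) we rescale by $r_0$ and take $p=q=3$. Up to a null set, $\Omega_r$ is covered by $a$ balls of radius $2r$ centered on its axis. Hence $g_a(r)^3\le4\ep_1^3$, and again we may take $a_*=1$.
\end{proof}

We turn to Theorem \ref{thm:grad}. A \emph{moving cylinder} of radius $r$ and vertex $(\gamma(t_0),t_0)$ is a set
\[
\cC=\{(x,t):\ t_0-r^2<t<t_0,\ x\in Z(t)\},\qquad Z(t)=\gamma(t)+Z_r,
\]
where $\gamma$ is a Lipschitz path with constant third component. We write $\theta\cC$ for the cylinder with the same path and vertex and with radius $\theta r$. To $\cC$ we attach the scaling invariant quantities
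\begin{gather*}
X=\Big(r^{-1}\sup_t\int_{Z(t)}|u|^2+r^{-1}\int_\cC|\na u|^2\Big)^{1/2},\qquad
H=r^{-3/2}\int_{t_0-r^2}^{t_0}\|\pi-(\pi)_{Z(t)}\|_{L^2(Z(t))}\,dt,\\
S=r^{-3/2}\|u\|_{L^2(\cC)},\qquad \delta=r^{-1/2}\|\na u_h\|_{L^2(\cC)},\qquad b=\|(u_h)_{Z(t)}-\dot\gamma_h\|_{L^2(t_0-r^2,t_0)},
\end{gather*}
and $Y=X+H$. Clearly $S\le Y$. If $\cC'\subset\cC$ has radius $r'$, then
\begin{equation}\label{incl}
Y(\cC')\le(r/r')^{3/2}Y(\cC).
\end{equation}
We also note that, by the Sobolev--Poincar\'e inequality,
\begin{equation}\label{means}
|(u_h)_{x'+Z_{r'}}-(u_h)_{x+Z_r}|\le c\,r'^{-1/2}\|\na u_h\|_{L^2(x+Z_r)}\qquad\text{if }x'+Z_{r'}\subset x+Z_r .
\end{equation}
The point of the next lemma is that no term is cubic in $Y$.

\begin{Lemma}\label{lem:lin}
Let $\cC$ lie in the domain of a suitable weak solution, and let $\delta\le1$ and $\theta\le\frac14$. Then
\[
H(\theta\cC)\le c\,\theta H+c_\theta\delta X,\qquad Y(\theta\cC)^2\le(c\,\theta^{1/2}+c_\theta\delta)Y^2+c_\theta\,bSY,
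\]
where the quantities on the right are those of $\cC$.
\end{Lemma}

\begin{proof}
We may take $r=1$ and $t_0=0$. Spatial norms are over $Z(t)$. Since $\p_3u_3=-\dv_hu_h$,
\begin{equation}\label{d3}
|\p_3u|\le c|\na u_h|,\qquad|\p_iu_j\p_ju_i|\le c|\na u_h||\na u| .
\end{equation}
Let $\pi_1$ be the Newtonian potential of $1_{Z(t)}\p_iu_j\p_ju_i$. Its kernel is locally in $L^2$, so $\int\|\pi_1\|_2\,dt\le c\delta X$. The function $\pi_2=\pi-\pi_1$ is harmonic in $Z(t)$, and therefore
\[
\int_{-1}^0\|\na\pi_2\|_{L^\infty(\gamma(t)+Z_{1/2})}\,dt\le c(H+\delta X)\le cY .
\]
These two bounds give the estimate for $H(\theta\cC)$.

Let $\psi=(\theta^2-t)^{-3/2}e^{-|x|^2/(4(\theta^2-t))}\zeta$, where the cutoff $\zeta$ equals $1$ on $Z_{1/4}\times(-\frac1{16},0]$ and is supported in $Z_{1/2}\times(-\frac14,0]$. Then $|(\p_t+\Delta)\psi|\le c$, $\|\psi(t)\|_2\le c\theta^{-3/2}$ and $|\na\psi|\le c_\theta$. After approximating $\gamma$ by smooth paths, we may use $\phi(x,t)=\psi(x-\gamma(t),t)$ in the local energy inequality. This gives
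\[
\theta^{-2}X(\theta\cC)^2\le c\,(Y^2+|I_1|+|I_2|+|I_3|),
\]
where
\[
I_1=\int_\cC\pi u\cdot\na\phi,\qquad I_2=\int_\cC|u|^2(u_h-\dot\gamma_h)\cdot\na_h\phi,\qquad I_3=\int_\cC|u|^2u_3\,\p_3\phi .
\]
First,
\[
|I_1|=\Big|\int_\cC\pi_1u\cdot\na\phi-\int_\cC\phi\,u\cdot\na\pi_2\Big|\le c_\theta\delta Y^2+c\,\theta^{-3/2}Y^2 .
\]
Next,
\[
|I_2|\le c_\theta\int\Big(\|u_h-(u_h)_{Z(t)}\|_6\|u\|_3\|u\|_2+|(u_h)_{Z(t)}-\dot\gamma_h|\,\|u\|_2^2\Big)dt\le c_\theta(\delta Y^2+bSY).
\]
In $I_3$ we may subtract from $f=|u|^2u_3$ its mean on each vertical segment of $Z(t)$. Let $m(x_h,t)$ be the integral of $|\p_3u|$ over that segment. For two points $x,x'$ on it, $|f(x)-f(x')|\le c\,m\,(|u(x)|^2+|u(x')|^2)$. By \eqref{d3} and Ladyzhenskaya's inequality on horizontal discs,
\[
|I_3|\le c_\theta\int_\cC m|u|^2\le c_\theta\iint\|m\|_{L^2_{x_h}}\|u\|^2_{L^4_{x_h}}\,dx_3dt\le c_\theta\int\|\na u_h\|_2\|u\|_2\|u\|_{H^1}\,dt\le c_\theta\delta Y^2 .
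\]
Collecting these estimates and adding the one for $H(\theta\cC)$ proves the lemma.
\end{proof}

From now on we fix absolute constants $\theta$ and $\delta_0$ such that $\delta\le\delta_0$ implies
\begin{equation}\label{lin}
H(\theta\cC)\le\tfrac12H+cX,\qquad Y(\theta\cC)^2\le\tfrac1{32}Y^2+c\,bSY .
\end{equation}
We call $\cC$ \emph{adapted} if $b=0$. Extending $u$ by zero and applying Carath\'eodory's existence theorem to $\dot\gamma_h=(u_h)_{\gamma+Z_r}$, we find adapted cylinders with any vertex and radius. Put $\sigma=\theta/2$.

\begin{Lemma}\label{lem:adapt}
There is an absolute $\delta_1\in(0,\delta_0]$ with the following property. Let $\cC_k$, $k\ge0$, be adapted cylinders with a common vertex and radii $r_k=\sigma^kR$. Suppose that $\cC_0$ lies in the domain of the solution, and that $\delta\le\delta_1$ for every moving cylinder in $\cC_0$ with this vertex. Then $Y(\cC_k)\le2^{-k}Y(\cC_0)$.
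\end{Lemma}

\begin{proof}
Assume that $\cC_k\subset\cC_0$, and follow the paths $\gamma_k,\gamma_{k+1}$ backward from the vertex for a time at most $r_{k+1}^2$. As long as $|\gamma_{k+1}-\gamma_k|\le r_{k+1}$, integration of \eqref{means} gives $|\gamma_{k+1}-\gamma_k|\le c\,\delta_1(r_kr_{k+1})^{1/2}$. This is less than $r_{k+1}$ if $\delta_1$ is small. By continuity, $\cC_{k+1}\subset\theta\cC_k$. Now \eqref{incl} and \eqref{lin} give $Y(\cC_{k+1})^2\le8\,Y(\theta\cC_k)^2\le\frac14Y(\cC_k)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
Put $\ep=2\ep_2^{1/2}$. We write $Y(r)$, $b(r)$ and so on for the quantities of the fixed cylinder $Z_r\times(-r^2,0)$, with $\gamma=0$. After rescaling, the solution is defined in $Q_4$ and $\delta(r)\le\ep\le\delta_0$ for all $r\le1$. The splitting $\pi=\pi_1+\pi_2$, made in $Z_2$, shows that $H(1)<\infty$. Iterating the first inequality of \eqref{lin} and using $X(r)\le r^{-1/2}X(1)$, we find
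\begin{equation}\label{triv}
Y(r)\le K_1r^{-1/2},\qquad 0<r\le1,
\end{equation}
with $K_1$ depending on the solution. Summing \eqref{means} over the dyadic scales between $r$ and $\rho$, and using $|(u_h)_{Z_\rho}|\le c\,Y(\rho)/\rho$, we also get
\begin{equation}\label{drift}
b(r)\le c\,\ep\Big(1+\log\frac\rho r\Big)+c\,\frac r\rho\,Y(\rho),\qquad r\le\rho\le1 .
\end{equation}

The main step is to show that there is an absolute $\Lambda_0$ such that, for all $\ep$ below an absolute constant, all $\Lambda\ge\Lambda_0$ and all $r\le\Lambda^{-3/2}$,
\begin{equation}\label{claim}
Y(\rho)\le\Lambda\ \text{ for }r\le\rho\le\Lambda^{3/2}r\quad\Longrightarrow\quad Y(\theta r)\le\Lambda/2 .
\end{equation}
Let $L=\Lambda^{1/2}r$. By \eqref{drift}, with $\rho=\Lambda^{3/2}r$,
\begin{equation}\label{blog}
b(r)+b(L)\le c\log\Lambda .
\end{equation}
The function $x_3\mapsto1_{\{|x_3|<L\}}\int_{-L^2}^0\int_{B_L'}|\na u_h|^2dx_hdt$ has integral at most $\ep^2L$. By the Hardy--Littlewood inequality, there is a height $h$ with $|h|<L/4$ at which its maximal function is at most $c\ep^2$. Consequently every moving cylinder in $Z_L\times(-L^2,0)$ with $\gamma_3=h$ has $\delta\le c\ep\le\delta_1$.

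Fix $t_0\in(-r^2,0)$ and put $R=L/\log^2\Lambda$, so that $r\le R\le L/4$ for large $\Lambda$. Let $\cC_k$ be adapted cylinders with vertex $(he_3,t_0)$ and radii $\sigma^kR$. As long as the path of $\cC_0$ satisfies $|\gamma_h|\le L/2$, we get from \eqref{means} and \eqref{blog} that
\[
|\gamma_h|\le R\,b(L)+c\,\ep(RL)^{1/2}\le cL/\log\Lambda<L/2 .
\]
Hence $\cC_0\subset Z_L\times(-L^2,0)$, and $Y(\cC_0)\le\Lambda\log^3\Lambda$ by \eqref{incl}. Let $k$ be the largest integer with $\sigma^kR\ge r$, and define $\alpha\in(0,1)$ by $\sigma^\alpha=\frac12$. For large $\Lambda$, Lemma \ref{lem:adapt} gives
\[
Y(\cC_k)\le2(r/R)^\alpha\Lambda\log^3\Lambda\le\Lambda^{1-\alpha/3}.
\]
Letting $t\uparrow t_0$ and using weak continuity, we obtain
\[
r^{-1}\int_{he_3+Z_r}|u(x,t_0)|^2dx\le c\,\Lambda^{2-2\alpha/3}\qquad\text{for all }t_0\in(-r^2,0).
\]
For a.e.\ $x\in Z_r$ and a.e.\ $t$ we have $|u(x,t)-u(x+he_3,t)|^2\le L\int_{-L}^L|\p_3u|^2dx_3$. By \eqref{d3}, it follows that
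\[
S(r)^2\le c\,\Lambda^{2-2\alpha/3}+c\,\ep^2(L/r)^2\le c\,\Lambda^{2-2\alpha/3}.
\]
Now \eqref{lin} and \eqref{blog} give $Y(\theta r)^2\le\frac1{32}\Lambda^2+c\,\Lambda^{2-\alpha/3}\log\Lambda$. This proves \eqref{claim}.

By \eqref{triv}, if $\Lambda\ge\Lambda_0$ is large enough in terms of $K_1$, then $Y\le\Lambda$ on $[\theta\Lambda^{-3/2},1]$. Repeated use of \eqref{claim} extends this bound to $(0,1]$. Moreover, whenever $\Lambda\ge\Lambda_0$ and $Y(r)\le\Lambda$ for all small $r$, \eqref{claim} shows that $Y(r)\le\Lambda/2$ for all small $r$. So $Y(r)\le\Lambda_0$ for all small $r$.

Finally, \eqref{drift} with $\rho=r/\ep$ gives $b(r)\le c\,\ep(\log\frac1\ep+\Lambda_0)$ for small $r$. If $\ep$ is a sufficiently small absolute constant, \eqref{lin} and $S\le Y$ yield $Y(\theta r)\le\frac12Y(r)$ for such $r$. Thus $Y(r)\to0$, and the origin is regular by Proposition \ref{prop:CKN}(b).
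\end{proof}

\section{Applications of the interior regularity criteria}

In this section and the next, $(u,\pi)$ is a suitable weak solution of \eqref{NS} in $Q_1$, $L^{p,\ell}$ denotes the Lorentz space, and constants may depend on $p$. We consider the condition
\begin{equation}\label{weak}
\|u_h\|_{L^{q,\infty}(-1,0;L^{p,\infty}(B_1))}\le M,\qquad\frac3p+\frac2q=1,\quad3\le p<\infty,
\end{equation}
where $L^{\infty,\infty}=L^\infty$. We shall use the inequality
\begin{equation}\label{lor}
\|f\|_{L^{p_1}(S)}\le c(p,p_1)\,|S|^{\frac1{p_1}-\frac1p}\|f\|_{L^{p,\infty}(S)},\qquad 1\le p_1<p .
\end{equation}

\subsection{Ladyzhenskaya--Prodi--Serrin's criterion}

\begin{Theorem}\label{thm:LPS}
Assume \eqref{weak}. Then
\begin{equation}\label{typeI}
K:=\sup\big\{(A+E+C+D)(r,z_0):\ z_0\in B_{1/2}\times(-\tfrac14,0],\ 0<r\le\tfrac12\big\}<\infty .
\end{equation}
At every $z_0\in B_1\times(-1,0]$ we have $\limsup_{r\to0}(A+E+C+D)(r,z_0)\le c(M,p)$. If $M\le\ep_4(p)$, where $\ep_4(p)>0$ depends only on $p$, then all these points are regular.
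\end{Theorem}

\begin{Remark}
For $3<p<\infty$ and $\ell<\infty$, the norm of $L^{q,\ell}_tL^{p,\infty}_x$ is small on short time intervals, so $u$ is regular if $u_h$ belongs to this space. Thus for $p<\infty$ the hypothesis on $u_3$ in \cite[Theorem 4.1]{WZ} is not needed for suitable weak solutions.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{thm:LPS}]
Since $\frac1p+\frac1q=\frac12-\frac1{2p}$, there are $p_1\in(2,p)$ and $q_1\in(2,q)$ with $\frac1{p_1}+\frac1{q_1}<\frac12$. By \eqref{lor} in space and in time, $G(u_h,p_1,q_1;r,z_0)\le cM$ whenever $Q_r(z_0)\subset Q_1$. The last two assertions now follow from Theorem \ref{thm:vel} and \eqref{CD}.

For \eqref{typeI}, rescale $Q_{1/2}(z_0)$ to $Q_1$. By \eqref{ga}, Proposition \ref{prop:long} applies with $a_*$ and $K_0$ bounded independently of $z_0$. This bounds $A+E$, and then \eqref{interp} and \eqref{press} bound $C+D$.
\end{proof}

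\subsection{Escauriaza--Seregin--\v Sver\'ak's criterion}

\begin{Theorem}\label{thm:ESS}
If $u_h\in L^\infty(-1,0;L^{3,\ell}(B_1))$ for some $\ell<\infty$, in particular if $u_h\in L^\infty(-1,0;L^3(B_1))$, then $u$ is regular in $B_1\times(-1,0]$.

More generally, $(0,0)$ is regular if \eqref{weak} holds and
\begin{equation}\label{final}
\liminf_{r\to0}\ r^{-2}\int_{B_r}|u_h(x,0)|\,dx=0 .
\end{equation}
\end{Theorem}

We follow the blow-up scheme of \cite{ESS,WZ}. In \cite{WZ} the hypotheses on $u_3$ serve to bound the scaled energy and to make the third component of the limit vanish at the final time. Here the first task is done by Theorem \ref{thm:LPS}, and the second by the lemma below.

Let $\mathcal A_K$ be the class of pairs which are suitable weak solutions in every $Q_R$ and satisfy $(A+E+C+D)(r,z_0)\le K$ for all $r>0$ and $z_0\in\R^3\times(-\infty,0]$. We use the standard compactness property of suitable weak solutions \cite{Lin,ESS}. If a sequence $(u^k,\pi^k)$ satisfies each of these bounds for all large $k$, then a subsequence converges to an element of $\mathcal A_K$. For every $R$, the velocities converge in $L^3(Q_R)$, and weakly in $L^2(B_R)$ at every time $t\le0$.

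\begin{Lemma}\label{lem:liou}
Let $(v,\varpi)\in\mathcal A_K$, and suppose that $v_h(\cdot,t)\in L^{p,\infty}(\R^3)$ for a.e.\ $t$, where $3\le p<\infty$. Then, as $|\xi|\to\infty$,
\[
v(\cdot+\xi,\cdot)\to0\ \text{ in }L^3(Q_R),\qquad v(\cdot+\xi,0)\rightharpoonup0\ \text{ in }L^2(B_R),\qquad\text{for every }R.
\]
\end{Lemma}

\begin{proof}
By compactness it suffices to show that $w=0$ for every limit $(w,\varpi')\in\mathcal A_K$ of translates with $|\xi_j|\to\infty$. For a.e.\ $t$ and every $\lambda>0$, the function $v_h(\cdot,t)$ is integrable on the set $\{|v_h(\cdot,t)|>\lambda\}$. Hence $\int_{B_R(\xi_j)}|v_h(x,t)|dx\to0$, and so $w_h=0$.

The equations for $w$ now reduce to
\[
\p_3w_3=0,\qquad\na_h\varpi'=0,\qquad(\p_t-\Delta_h)w_3=-\p_3\varpi' .
\]
Thus $w_3=w_3(x_h,t)$, and the bound $A(w,r)\le K$ for large $r$ gives $\|w_3(t)\|^2_{L^2(\R^2)}\le cK$. The distribution $(\p_t-\Delta_h)w_3$ does not depend on $x_h$. Testing it with $R^{-2}\varphi(x_h/R)\psi(t)$ and letting $R\to\infty$, we see that it vanishes. So $w_3$ solves the heat equation, and $\|w_3(t)\|_\infty\le cK^{1/2}(t-t')^{-1/2}$ for all $t'<t$. Letting $t'\to-\infty$ gives $w_3=0$.
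\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ESS}]
Under the first hypothesis we may assume $\ell\ge3$. Weak continuity gives $u_h(\cdot,t_0)\in L^{3,\ell}(B_1)$ for every $t_0$, and therefore
\[
r^{-2}\int_{B_r(x_0)}|u_h(x,t_0)|\,dx\le c\,\|u_h(\cdot,t_0)\|_{L^{3,\ell}(B_r(x_0))}\to0 .
\]
By translation and scaling, it is thus enough to prove the second statement.

By \eqref{final} there are $\rho_k\to0$ with $\mu_k:=\rho_k^{-2}\int_{B_{\rho_k}}|u_h(x,0)|dx\to0$. Choose $R_k\to\infty$ with $R_k^2\mu_k\to0$, and put
\[
r_k=\rho_k/R_k,\qquad u^k=r_ku(r_kx,r_k^2t),\qquad\pi^k=r_k^2\pi(r_kx,r_k^2t).
\]
By \eqref{typeI}, a subsequence converges to some $(v,\varpi)\in\mathcal A_K$. The norm in \eqref{weak} is scaling invariant, so Fatou's lemma gives $v_h(\cdot,t)\in L^{p,\infty}(\R^3)$ for a.e.\ $t$, and Lemma \ref{lem:liou} applies.

Since $\int_{B_{R_k}}|u_h^k(x,0)|dx=R_k^2\mu_k\to0$, we have $v_h(\cdot,0)=0$. As $v(\cdot,0)$ is divergence free, it does not depend on $x_3$. Lemma \ref{lem:liou} with $\xi=je_3$, $j\to\infty$, then shows that
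\[
v(\cdot,0)=0 .
\]

Fix $T>0$. By Lemma \ref{lem:liou} there is $R$ such that $C(v,1,z_0)\le\ep_K$ for $|x_0|\ge R$ and $-T\le t_0\le0$. By Proposition \ref{prop:CKN}(a), $v$ and its spatial derivatives are bounded in $\{|x|>R\}\times(-T,0)$. The vorticity $\omega=\na\times v$ satisfies
\[
\p_t\omega-\Delta\omega=\omega\cdot\na v-v\cdot\na\omega,\qquad\omega(\cdot,0)=0 .
\]
Proposition \ref{prop:ESS}(a) gives $\omega=0$ in $\{x_3>R\}\times(-T,0)$.

By Proposition \ref{prop:CKN}(c), almost every $t\in(-T,0)$ has a neighborhood $I$ such that $v$ and its spatial derivatives are bounded in $B_{2R}\times I$, and hence in $\R^3\times I$. Proposition \ref{prop:ESS}(b), applied in large balls, gives $\omega=0$ in $\R^3\times I$. So $v(\cdot,t)$ is harmonic for a.e.\ $t$, and the bound $A(v,r)\le K$ for large $r$ forces $v=0$.

It follows that $C(u,r_k)=C(u^k,1)\to0$. Since $D(\pi,r_k)\le K$, the origin is regular by Proposition \ref{prop:CKN}(a).
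\end{proof}

\section{The number of singular points}

\begin{Theorem}\label{thm:number}
Assume \eqref{weak}. For every $t_0\in(-1,0]$, the number of singular points in $B_1\times\{t_0\}$ is at most a constant which depends only on $M$ and $p$.
\end{Theorem}

\begin{proof}
Once Theorem \ref{thm:LPS} is known, the count is of the same kind as in \cite{WZ,CWY,Se2}. Let $z_j=(x_j,t_0)$, $1\le j\le n$, be distinct singular points. For small $r$ the balls $B_r(x_j)$ are disjoint and lie in $B_1$, and $(A+E+C+D)(r,z_j)\le c(M,p)+1$. By Proposition \ref{prop:KRZ}, $C(u_h,r,z_j)$ is bounded below by a positive constant depending only on $M$ and $p$. From $\|f\|_{3}\le\|f\|_2^{1/6}\|f\|_{10/3}^{5/6}$ and \eqref{interp} we deduce that
\[
r^{-3}\int_{Q_r(z_j)}|u_h|^2\ge\ep_5(M,p)>0 .
\]
We sum over $j$, and apply \eqref{lor} on the union of the balls and then in time:
\[
n\,\ep_5\le c\,r^{-3}(nr^3)^{1-\frac2p}\int_{t_0-r^2}^{t_0}\|u_h(t)\|_{L^{p,\infty}(B_1)}^2dt\le c\,n^{1-\frac2p}M^2 .
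\]
Hence $n\le(cM^2/\ep_5)^{p/2}$.
\end{proof}

\section{Appendix}

Here we prove the two estimates used in Lemma \ref{lem:step}. We assume \eqref{adm} with $p\le4$, use the variables \eqref{var}, and write $N=N_a(r)$. Norms in $s$ are over $(-1,0)$, and $p',q'$ are the conjugate exponents. No constant depends on $a$.

\begin{Lemma}\label{lem:aniso}
Let $e_r(y_3,s)=\int_{B'_{1/2}}|U|^2dy_h$. Then
\[
\|e_r\|_{L^2((-1,1)\times(-1,0))}+\big\||U|^2\big\|_{L^1_sL^2(Z_{1/2})}+\big\||U|^2\big\|_{L^{q'}_sL^{p'}(Z_{1/2})}\le cN .
\]
\end{Lemma}

\begin{proof}
With norms over $Z_1$, put $m(s)=\|U\|_2+\|V\|_2$ and $n(s)=\|U\|_2+\|\na^aU\|_2$. Then
\[
\|m\|_{L^q_s}+\|n\|_{L^2_s}\le cN^{1/2}.
\]
Take a cutoff $\chi\in C_c^\infty(B_1')$ equal to $1$ on $B'_{1/2}$, and set $e=\int\chi^2|U|^2dy_h\ge e_r$. Since $U_h=a^{-1}V$ and $\p_3U_3=-\dv_hV$,
\[
\tfrac12\p_3e=\int\chi^2\,V\cdot a^{-1}\p_3U_h\,dy_h+\int V\cdot\na_h(\chi^2U_3)\,dy_h .
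\]
Hence $\sup_{|y_3|<1}e\le c\,mn$. As $\int e\,dy_3\le N$ and $q\ge2$, we get $\iint e^2\le cN\int mn\,ds\le cN^2$.

Ladyzhenskaya's inequality in the plane gives
\[
\int_{Z_{1/2}}|U|^4\le c\,\sup_{|y_3|<1}e\int_{Z_1}|\na_h(\chi U)|^2\le c\,mn^3 .
\]
So $\||U|^2\|_{L^2(Z_{1/2})}\le c\,m^{1/2}n^{3/2}$, whose integral in $s$ is at most $cN$. Interpolating with the $L^1$ norm, we find
\[
\big\||U|^2\big\|_{L^{p'}(Z_{1/2})}\le c\,m^{1/p}n^{3/p}N^{1-2/p}.
\]
Condition \eqref{adm} says that $\frac1{pq}+\frac3{2p}\le\frac1{q'}$, so the last estimate follows from H\"older's inequality in $s$.
\end{proof}

\begin{Lemma}\label{lem:press}
In $Z_{1/4}\times(-1,0)$ one can write $\Pi=\Pi_0+\Pi_1+\Pi_2$, where
\begin{gather*}
\|\Pi_0\|_{L^1_sL^2_y}+\|\Pi_0\|_{L^{q'}_sL^{p'}_y}\le cN,\\
\|\Pi_1\|_{L^2_sL^2_y}\le c\sum_{2r\le\rho\le r_a}\Big(\frac r\rho\Big)^{1/2}N_a(\rho),\qquad
\|\Pi_2\|_{L^{3/2}_sL^\infty_y}\le cK_0r^{2/3}.
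\end{gather*}
\end{Lemma}

\begin{proof}
In the original variables, let $T[S]=(-\Delta)^{-1}\p_i\p_j(u_iu_j1_S)$ for $S\subset B_1$. We take for $\Pi_0,\Pi_1,\Pi_2$ the rescalings, as in \eqref{var}, of
\[
\pi_0=T[\Omega_{r/2}],\qquad\pi_1=\sum_{2r\le\rho\le r_a}T[\Omega_{\rho/2}\setminus\Omega_{\rho/4}],\qquad\pi_2=\pi-T[\Omega_{r_a/2}].
\]

The change of variables multiplies both sides of the Calder\'on--Zygmund inequality by the same factor. So $\|\Pi_0\|_{L^\nu}\le c\||U|^2\|_{L^\nu(Z_{1/2})}$ for $\frac43\le\nu\le2$, and the first estimate follows from Lemma \ref{lem:aniso}.

If $\rho\ge2r$, $x\in\Omega_{r/4}$ and $x'\notin\Omega_{\rho/4}$, then $|x-x'|\ge\rho/8$. Hence the term of $\pi_1$ with index $\rho$ is bounded at $(x,t)$ by
\[
c\int_{|x_3'|<a\rho}(\rho+|x_3-x_3'|)^{-3}\,a^2\,e_\rho\Big(\frac{x_3'}{a\rho},\frac t{\rho^2}\Big)\,dx_3' .
\]
By Young's inequality in $x_3$ and Lemma \ref{lem:aniso} at radius $\rho$, its norm in $L^2(\Omega_{r/4}\times(-r^2,0))$ is at most
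\[
c\,r\,\rho^{-2}a^2(a\rho^3)^{1/2}N_a(\rho)=c\,a^{5/2}r\rho^{-1/2}N_a(\rho).
\]
Rescaling multiplies this norm by $a^{-5/2}r^{-1/2}$, which gives the second estimate.

Finally, $\pi_2$ is harmonic in $\Omega_{r_a/2}$, and $\|\pi_2\|_{L^{3/2}(Q_1)}\le cK_0$ by \eqref{interp} and the Calder\'on--Zygmund inequality. The mean value property on balls of radius $r_a/4$ gives
\[
\|\pi_2\|_{L^{3/2}(-1,0;L^\infty(\Omega_{r_a/4}))}\le c\,a^2K_0 .
\]
Rescaling multiplies this norm by $a^{-2}r^{2/3}$, which gives the third estimate.
\end{proof}

\end{document}
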